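\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\vpi}{\varpi}
\newcommand{\ve}{\varepsilon}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\mc}{\mathcal}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{assA}{Assumption A}
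\newtheorem*{assB}{Assumption B}
\numberwithin{equation}{section}

\title[Rank zero quotients of modular Jacobians]{Rank zero quotients of
modular Jacobians over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every number field $K$ there are infinitely many
squarefree $N$ such that $J_0(N)$ has a nonzero new quotient, defined
over $\Q$, with only finitely many $K$-rational points. We also prove
that for any finite set of Dirichlet characters there are infinitely
many newforms of weight two and trivial character whose twists by these
characters all have nonzero central $L$-value.
\end{abstract}

\maketitle

\section{Introduction}

By a newform we always mean one of weight two and trivial character. If
$f$ is a newform of level $N$, we write $A_f$ for the associated quotient
of $J_0(N)$. Quotients of $J_0(N)$ with finitely many rational points are
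the basis of the work of Mazur \cite{mazur} and Merel \cite{merel} on
points of modular curves, and it is natural to ask whether there are
quotients with finitely many points over a given number field $K$.

When $K/\Q$ is abelian, a theorem of Kato \cite{kato} reduces this to
finding $f$ with $L(f,\chi,1)\neq 0$ for every character $\chi$ of
$\Gal(K/\Q)$. Moment estimates can treat only a few characters at a time.
Michel and VanderKam \cite{mv} treat three, under some conditions, and
deduce the existence of such quotients over cyclic fields of small
degree. For general $K$ the relevant $L$-functions are not known to be
automorphic. Mazur and Rubin \cite{mr-twists} constructed elliptic curves
of rank zero over every $K$, but their curves are twists by quadratic
characters of $K$ and need not come from $\Q$. We answer the question for
all $K$.

\begin{thm}\label{t:main}
Let $K$ be a number field. There are infinitely many newforms $f$, of
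pairwise coprime squarefree levels, such that $A_f(K)$ is finite. For
each of them, the $\p$-primary part of the Tate--Shafarevich group of
$A_f/K$ is finite for some prime $\p$ of the coefficient field of
$f$.\footnote{We choose $A_f$ in its isogeny class so that the full ring
of integers of the coefficient field acts on it.}
\end{thm}

For abelian fields we also obtain the analytic statement, with no bound
on the number of characters.

\begin{thm}\label{t:twists}
For every $m\geq 1$ there are infinitely many newforms $f$, of squarefree
level prime to $m$, such that $L(f,\chi,1)\neq 0$ for all primitive
Dirichlet characters $\chi$ of conductor dividing $m$.
\end{thm}

These are Corollaries \ref{c:main} and \ref{c:twists} below. Both follow
from Theorem \ref{t:general}, which says that a Selmer group can be
killed by level raising once a parity condition is met. In contrast with
\cite{mv}, we do not obtain a positive proportion of forms. We also have
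no control over $\dim A_f$, so we do not produce an elliptic curve over
$\Q$ of rank zero over $K$.

\subsection{}
Changing Selmer groups by level raising is a well-known technique; see
\cite{bd}, \cite{gp} and \cite{zhang}. Two difficulties arise when the
Selmer group is taken over a Galois extension $L/\Q$ with arbitrary group
$G$.

The first is parity. Each orthogonal irreducible representation $\tau$ of
$G$ has a multiplicity in the Selmer group, and a level raising prime
changes its parity by an amount depending only on $\dim\tau$ and
$\det\tau$. We must therefore know beforehand that the parity itself
depends only on these data. This is predicted by the parity conjecture
for Artin twists. It can be proved directly when the residual
representation is reducible, as in \cite{dd-isog} and \cite{cfks}, so we
start from an Eisenstein prime. Congruences modulo $p$ are then too weak
to control Selmer groups, and we need congruences modulo high powers of
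$p$. We obtain them from the relative deformation theory of Fakhruddin,
Khare and Patrikis \cite{fkp-duke}, \cite{fkp-invent}, which builds on
Ramakrishna's method \cite{ramakrishna}, with local conditions given by
$p$-adic manifolds as in \cite[\S 2]{fkp-tri}. Sweeting \cite{sweeting}
used relative deformation theory for level raising in the residually
irreducible case, and we use the language of ultraprimes from that paper.
General lifting theorems for mod $p^n$ representations are proved in
\cite{np}. We need additional control of the auxiliary primes, so we give
the lifting argument in full.

The second difficulty is that raising the level at $q$ changes the local
conditions at all primes of $L$ above $q$ at once. The Chebotarev theorem
does not control the interaction between these conjugate primes. We
encode all the interactions in an alternating form, and in Proposition
\ref{p:kill} we make this form nondegenerate without knowing its diagonal
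blocks. The idea of playing two sets of primes against each other comes
from the doubling method of Khare, Larsen and Ramakrishna \cite{klr}.

\section{Auxiliary prime constructions}\label{s:aux}

\subsection{The initial representation}\label{s:setup}

Let $\Gamma=\Gal(\overline{\Q}/\Q)$, let $\Gamma_v$ be a decomposition
group at $v$, and let $\Gamma_\Sigma$ be the maximal quotient of $\Gamma$
unramified outside $\Sigma\cup\{\infty\}$. Fix a finite Galois extension
$L/\Q$ with group $G$, a newform $f_0$ of level $N_0$, and a prime
$\p_0\mid p$ of its coefficient field. Let $E$ be the completion at
$\p_0$, with ring of integers $\co$ and uniformiser $\vpi$. Let $T$ be
the $\p_0$-adic Tate module of $A_{f_0}$, put $V=T\otimes_{\co}E$, and
let $\rho:\Gamma\to\GL_2(\co)$ be the action on $T$. Its determinant is
the cyclotomic character $\kappa$.

\begin{assA}
$ $
\begin{enumerate}
\item $N_0$ is squarefree, $p\geq5$, $p\nmid N_0$, and $f_0$ is ordinary
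at $\p_0$.
\item $L$ is unramified at the primes dividing $pN_0$.
\item Either $\bar\rho^{\mathrm{ss}}=1\oplus\bar\kappa$ or
$\bar\rho(\Gamma)=\GL_2(\F_p)$.
\end{enumerate}
\end{assA}

We assume this throughout. Let $S$ be the set of primes which divide
$pN_0$ or ramify in $L$. The representation $V|_{\Gamma_p}$ has a stable
line $V_p^+$ with unramified quotient $V_p^-$. Frobenius acts on $V_p^-$
by a unit $\alpha$, which is a Weil number of weight one and so is not a
root of unity.

Since $A_{f_0}$ has real multiplication and a prime of multiplicative
reduction, $\rho(\Gamma)$ is open in
$\{x\in\GL_2(\co):\det x\in\Z_p^\times\}$ by \cite{ribet}. Let $L_\infty$
be the compositum of $L$ and the field cut out by $\rho$. These two
fields have no ramified prime in common, so
\[
\mc G:=\Gal(L_\infty/\Q)=\rho(\Gamma)\times G .
\]
Choose a basis $e_1,e_2$ of $T$ in which a complex conjugation acts as
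$\diag(1,-1)$. For $\ve=\pm1$ fix $a_\ve\in\Z_p^\times$ of infinite
order, so close to $\ve$ that
\[
t_\ve:=\ve\cdot\diag(a_\ve,1)\in\rho(\Gamma).
\]

Let $\g\subset\End(T)$ be the trace zero submodule, which is self-dual,
and put $\g_E=\g\otimes E$. Put $W=V\otimes_E E[G]$. Here $\Gamma$ acts
on $E[G]$ by left multiplication, and right multiplication by inverses
gives a commuting action of $G$. All $G$-module structures below refer to
this second action. The determinant on $V$ and the standard symmetric
form on $E[G]$ give a perfect $G$-invariant alternating pairing
$W\times W\to E(1)$. Shapiro's lemma identifies the Bloch--Kato Selmer
groups $H^1_f(L,V)$ and $H^1_f(\Q,W)$.

\subsection{Cohomology with ultraprimes}\label{s:ultra}

We recall the formalism of \cite{sweeting} in the form that we need. Fix
a nonprincipal ultrafilter $\mathfrak U$ on the positive integers. The
phrase ``for almost all $n$'' refers to $\mathfrak U$.

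\begin{defn}
An \emph{ultraprime} is a sequence $q=(q_n)$ of primes outside $S$
tending to infinity, with a choice of Frobenius element
$\sigma_n\in\Gamma_{q_n}$ for each $n$. Its \emph{type} is the limit of
the $\sigma_n$ in $\mc G$ along $\mathfrak U$. In a finite set $Q$ of
ultraprimes we require the $n$-th terms to be distinct for almost all
$n$, and we denote the set of these terms by $Q_n$.
\end{defn}

For a finite $\co[\mc G]$-module $X$ and $i\leq2$, consider the
ultraproducts
\[
H^i(Q,X)=\prod\nolimits_{\mathfrak U}H^i(\Gamma_{S\cup Q_n},X),\qquad
H^i(q,X)=\prod\nolimits_{\mathfrak U}H^i(\Gamma_{q_n},X).
\]
They are finite, since the orders of the factors are bounded
independently of $n$. For $v\in S$ put $H^i(v,X)=H^i(\Gamma_v,X)$. If
$\Lambda$ is a stable lattice in an $E$-linear representation $M$ of
$\mc G$, put
\begin{gather*}
H^i(-,\Lambda)=\varprojlim_r H^i(-,\Lambda/\vpi^r),\qquad
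H^i(-,M)=H^i(-,\Lambda)\otimes E,\\
H^i(-,M/\Lambda)=\varinjlim_r H^i(-,\vpi^{-r}\Lambda/\Lambda).
\end{gather*}
Ultraproducts, direct limits, and inverse limits of finite groups are
exact. Hence the usual long exact sequences hold, the modules
$H^i(-,\Lambda)$ are finitely generated, and the following facts are
inherited from finite level.

\begin{enumerate}
\item[(U1)] If $q$ has type $\gamma$, there is an exact sequence
\[
0\to M/(\gamma-1)M\to H^1(q,M)\to M(-1)^{\gamma=1}\to0 .
\]
We call the first term the unramified subspace.
\item[(U2)] $H^1(Q,M)$ is the subspace of $H^1(Q\cup\{q\},M)$ consisting
of the classes unramified at $q$.
\item[(U3)] Local duality identifies $H^1(v,M^*(1))$ with the dual of
$H^1(v,M)$, and at an ultraprime the unramified subspaces are exact
annihilators. The images of $H^1(Q,M)$ and $H^1(Q,M^*(1))$ in the sums of
the local groups over $S\cup Q$ are exact annihilators.
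\end{enumerate}

The next lemma lets us return to finite level.

\begin{lem}\label{l:bounded}
Suppose that $M^\Gamma=0$, and let $\mc M_v\subset H^1(v,M/\Lambda)$ be
submodules, for $v\in S\cup Q$. Suppose that no line in $H^1(Q,M)$ maps
into $\mc M_v$ for every $v$. Then there is an integer $c$ such that, for
every $r$, $\vpi^c$ kills all classes in
$H^1(Q,\vpi^{-r}\Lambda/\Lambda)$ which map into every $\mc M_v$.
\end{lem}

\begin{proof}
The quotient of $H^1(Q,M)$ by the image of $H^1(Q,\Lambda)$ has finite
index in $H^1(Q,M/\Lambda)$. So every infinite submodule of
$H^1(Q,M/\Lambda)$ contains the image of a line, and the submodule
defined by the $\mc M_v$ is finite. The kernel of
$H^1(Q,\vpi^{-r}\Lambda/\Lambda)\to H^1(Q,M/\Lambda)$ is a quotient of
the finite group $(M/\Lambda)^\Gamma$.
\end{proof}

Now let $M$ be one of $W$, $\g_E$ and $\g_E(1)$. For $\gamma\in\mc G$,
let $\Delta_\gamma$ be the set of sequences $h=(h_n)$ in $\Gamma$ all of
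whose terms map to $\gamma$. It is a coset of the group
$\Delta=\Delta_1$. Given $y\in H^1(Q,M)$, we may evaluate cocycles at the
$h_n$ and pass to the limit, which gives an element
$y(h)\in M/(\gamma-1)M$. The map $y:\Delta\to M$ is a
$\Gamma$-equivariant homomorphism, and $y(\delta h)=y(\delta)+y(h)$ for
$\delta\in\Delta$.

\begin{lem}\label{l:cheb}
$ $
\begin{enumerate}
\item For every $h\in\Delta_\gamma$ there is an ultraprime $q\notin Q$ of
type $\gamma$ such that $\loc_q y=y(h)$ for all $y\in H^1(Q,M)$ and all
three choices of $M$.
\item If $y\neq0$ then $y(\Delta)\neq0$.
\item If $Y\subset H^1(Q,W)$ is an $E[G]$-submodule, the image of
$\Delta$ in $\Hom_{E[G]}(Y,W)$ is open.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix a lattice $\Lambda$ in each $M$. Consider the finite Galois
extension cut out by $L$, by $\rho \bmod \vpi^n$, and by all cocycles of
$\Gamma_{S\cup Q_n}$ with values in the $\Lambda/\vpi^r$ for $r\leq n$.
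By the Chebotarev theorem there is a prime $q_n>n$ outside $S\cup Q_n$
with a Frobenius element agreeing with $h_n$ on this extension. The
sequence $(q_n)$ has the required property.

(2) The group $\mc G$ has a normal subgroup which is open in
$\SL_2(\co)$. This subgroup has no invariants in $M$ and its Lie algebra
is semisimple. By \cite{lazard} and inflation--restriction we get
$H^1(\mc G,M)=0$, and the groups $H^1(\mc G,\Lambda/\vpi^r)$ have bounded
order. Suppose that $y\in H^1(Q,\Lambda)$ vanishes on $\Delta$. For each
$r$, almost all components of $y \bmod \vpi^r$ then vanish on
$\Gal(\overline\Q/L_\infty)$, so they are inflated from $\mc G$. Thus $y$
is torsion.

(3) The image is bounded. It is closed, by a diagonal argument (the
countable saturation of ultraproducts). So it is a $\Z_p$-submodule, and
it suffices to show that it spans over $\Q_p$. The span is stable under
the $\Q_p$-algebra generated by $\mc G$ in $\End(W)$. By the description
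of $\mc G$, this algebra is $\End_E(V)\otimes_E E[G]=\End_{E[G]}(W)$.
Since $W$ is free over the semisimple algebra $E[G]$, the span is
$\Hom_{E[G]}(Y/Y_0,W)$ for some submodule $Y_0$. By (2), $Y_0=0$.
\end{proof}

\subsection{Families of local lifts}\label{s:families}

The following is a coordinate version of the local conditions of
\cite[\S 4]{fkp-duke} and \cite[\S 2.1]{fkp-tri}.

\begin{defn}
A \emph{family} of dimension $d$ at a prime $v$ is a continuous
homomorphism $\Theta:\Gamma_v\to\GL_2(\co[[x_1,\dots,x_d]])$ with
determinant $\kappa$ and the following properties. Put
$\rho_v=\Theta(0)$, and let $\Gamma_v$ act on $\g$ through $\rho_v$.
\begin{enumerate}
\item The linear term $\ell:\co^d\to Z^1(\Gamma_v,\g)$ of
$\Theta\rho_v^{-1}$ is injective.
\item The saturation $Z_v$ of its image contains all coboundaries.
\end{enumerate}
The family has \emph{depth at most $b$} if
$\vpi^bZ_v\subset\ell(\vpi\co^d)$. In that case, for $\xi\in\vpi^bZ_v$
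we put $\rho_v[\xi]=\Theta(\ell^{-1}\xi)$.
\end{defn}

If $i\geq j\geq 2b$, $\xi\in\vpi^jZ_v$ and $\eta\in\vpi^iZ_v$, then
$\ell^{-1}\xi$ and $\ell^{-1}\eta$ are divisible by $\vpi^{j-b}$ and
$\vpi^{i-b}$ respectively. Expanding $\Theta$ gives
\begin{equation}\label{e:taylor}
\rho_v[\xi+\eta]\equiv(1+\eta)\,\rho_v[\xi]\pmod{\vpi^{i+j-2b}}.
\end{equation}

We use the families below. For $v\in S$ they satisfy
$\rho_v=\rho|_{\Gamma_v}$.

\subsubsection{}
For $v\mid N_0$, take the conjugates of $\rho_v$ by the formal group of
$\SL_2$. This family has dimension $3$, because $\g_E^{\Gamma_v}=0$ for a
Steinberg representation. For $v\in S$ not dividing $pN_0$, take all
unramified lifts with determinant $\kappa$. This family also has
dimension $3$.

\subsubsection{}
For $v=p$, use a basis of $T$ adapted to $V_p^+$, and consider the lifts
$\left(\begin{smallmatrix}\kappa\psi^{-1}&*\\0&\psi\end{smallmatrix}\right)$
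with $\psi$ unramified. At $\rho_p$ we have $\psi^2\neq1$. So
$H^2(\Gamma_p,E(\kappa\psi^{-2}))=0$, and
$Z^1(\Gamma_p,E(\kappa\psi^{-2}))$ has dimension $2$. The rigid space of
these lifts is therefore smooth of dimension $3$ at $\rho_p$. Restrict to
a small polydisc around $\rho_p$, and conjugate by
$u^-(z)=\left(\begin{smallmatrix}1&0\\z&1\end{smallmatrix}\right)$ for a
new variable $z$. The derivative in $z$ is not upper triangular, since
the diagonal characters are distinct. We obtain a family of dimension
$4$.

\subsubsection{}\label{s:steinberg}
Let $q$ be an ultraprime of type $(t_\ve,g)$, and let $v=q_n$. Put
$u^+(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and
write $u^\pm(x)=1+xn^\pm$. Let $\iota_n$ generate the maximal pro-$p$
quotient of inertia at $v$. Define a tamely ramified family of dimension
$3$ by
\begin{align*}
\sigma_n&\mapsto \ve\,u^-(z)\,u^+(x)\diag(q_n,1)\,u^-(-z),\\
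\iota_n&\mapsto u^-(z)\,u^+(y)\,u^-(-z).
\end{align*}
Its linear term sends $\sigma_n$ to $xn^++(1-q_n^{-1})zn^-$ and $\iota_n$
to $yn^+$. Hence $Z_v$ consists of the cocycles $\phi$ with
$\phi(\sigma_n)\in\co n^+\oplus\co n^-$ and $\phi(\iota_n)\in\co n^+$.

The $q_n$ converge $p$-adically along $\mathfrak U$ to $a_\ve\neq1$. So
the depth is bounded by a constant for almost all $n$. Moreover, for each
$j$ we have $\rho_v\equiv\rho|_{\Gamma_v}\pmod{\vpi^j}$ for almost all
$n$.

\section{Rank zero lifting theorems}\label{s:lifting}

From now on every ultraprime has type $(t_\ve,g)$ for some $\ve$ and $g$.

\subsection{Selmer groups over $L$}\label{s:selmer}

The local duality pairings on the spaces $H^1(v,W)$ are symmetric and
$G$-invariant. We call a subspace \emph{Lagrangian} if it equals its own
annihilator. Recall that any three Lagrangian subspaces of a quadratic
space, over a field of characteristic not $2$, satisfy
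\begin{equation}\label{e:three}
\dim(X\cap Y)+\dim(Y\cap Z)+\dim(Z\cap X)\equiv\dim X\pmod 2 .
\end{equation}
We use this to compare Selmer groups, as in \cite[\S 1]{mr-local}.

For a prime $v\neq p$ we have $H^1(\Gamma_v,W)=0$. This follows from
duality and the Euler characteristic formula, since an abelian variety
has finite torsion over a local field of characteristic zero. For an
ultraprime $q$ put $V_q^+=Ee_1$ and $V_q^-=V/V_q^+$. For $v=p$ or $v$ an
ultraprime, put $W_v^\pm=V_v^\pm\otimes E[G]$. Define
\[
\Sel(Q)=\ker\Bigl(H^1(Q,W)\to\bigoplus_{v\in Q\cup\{p\}}H^1(v,W_v^-)\Bigr).
\]
As $f_0$ is ordinary, the condition at $p$ is the Bloch--Kato condition.
It is Lagrangian, and $\Sel(\emptyset)=H^1_f(L,V)$.

Let $q$ have type $(t_\ve,g)$. Since $a_\ve$ has infinite order, (U1)
gives
\[
H^1(q,W)=U_q\oplus U_q^*,\qquad U_q\cong E[G]/(g-\ve)E[G].
\]
Here $U_q$ is the unramified subspace, and $U_q^*=H^1(q,W_q^+)$ is the
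condition imposed in $\Sel(Q)$ when $q\in Q$. Both are Lagrangian, so
they are dual to each other. We call $q$ \emph{split} if it has type
$(t_1,1)$, in which case $U_q\cong E[G]$. We call $q$ \emph{silent} if it
has type $(t_{-1},1)$. In that case $H^1(q,W)=0$, so adding $q$ to $Q$
does not change $\Sel(Q)$.

\begin{defn}
An $E[G]$-module is \emph{symplectic} if it has a nondegenerate invariant
alternating form.
\end{defn}

This condition can be tested over $\overline E$. It holds if and only if
the module is self-dual and every orthogonal irreducible representation
of $G$ over $\overline E$ occurs in it with even multiplicity. Write
$s_\tau=\dim H^1_f(\Q,V\otimes\tau)$ for an irreducible $\tau$. This is
the multiplicity of $\tau^*$ in $\Sel(\emptyset)$.

\begin{assB}
There are $g\in G$ and $\ve\in\{\pm1\}$ such that
$s_\tau\equiv\dim\tau^{g=\ve}\pmod 2$ for every orthogonal irreducible
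representation $\tau$ of $G$.
\end{assB}

\begin{lem}\label{l:flip}
Suppose that Assumption B holds, and let $q$ have type $(t_\ve,g)$. Then
$\Sel(\{q\})$ is symplectic.
\end{lem}

\begin{proof}
The Greenberg--Wiles formula \cite[\S 2.3]{ddt} gives
\[
s_\tau-s_{\tau^*}=\dim H^1_f(\Q_p,V\otimes\tau)-\dim H^0(\R,V\otimes\tau)
=\dim\tau-\dim\tau=0 .
\]
So $\Sel(\emptyset)$ is self-dual. Let $X\subset H:=H^1(q,W)$ be the
image of the Selmer group with no condition at $q$. It is Lagrangian by
(U3). The groups $\Sel(\emptyset)$ and $\Sel(\{q\})$ are extensions of
$X\cap U_q$ and $X\cap U_q^*$ respectively by one and the same module.

For a $G$-stable Lagrangian $Y\subset H$, the dual of $X\cap Y$ is
$H/(X+Y)$. In the representation ring we therefore have
\[
[X\cap Y]-[(X\cap Y)^*]=[X]+[Y]-[H].
\]
Since $U_q$ is self-dual, the right side is the same for $Y=U_q$ and
$Y=U_q^*$. Hence $\Sel(\{q\})$ is self-dual.

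If $\tau$ is orthogonal, then $\Hom_G(\tau,H\otimes\overline E)$ is a
quadratic space. Apply \eqref{e:three} to the subspaces defined by $X$,
$U_q$ and $U_q^*$. It shows that the multiplicity of $\tau$ in
$\Sel(\{q\})$ is congruent to $s_\tau+\dim\tau^{g=\ve}$ modulo $2$, so it
is even.
\end{proof}

\begin{prop}\label{p:kill}
If $\Sel(Q)$ is symplectic, there is a nonempty finite set $P$ of split
ultraprimes such that $\Sel(Q\cup P)=0$.
\end{prop}

\begin{proof}
For a set $P$ of split ultraprimes outside $Q$, write
$H_P=U_P\oplus U_P^*$ for the sum of the local groups at $P$. Let
$\Sel^P\subset H^1(Q\cup P,W)$ be defined by the conditions of $\Sel(Q)$,
with no condition at $P$. By (U3) its image in $H_P$ is Lagrangian. All
forms and pairings in this proof are $G$-invariant.

\emph{Step 1: a reference Lagrangian.} By Lemma \ref{l:cheb}, any nonzero
class has nonzero localisation at some split ultraprime. So there is a
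set $P_0$ of $r$ split ultraprimes, with $r>0$ even, such that $\Sel(Q)$
injects into $U:=U_{P_0}$. Then $\Sel^P\to H_P$ is injective for every
$P\supset P_0$, and we regard it as an inclusion. Put $X=\Sel^{P_0}$, so
that $X\cap U=\Sel(Q)$.

The projection of $X$ to $U^*=U_{P_0}^*$ is the annihilator $Y$ of
$\Sel(Q)$. Since $X$ is Lagrangian, there is an alternating form $\Phi_0$
on $Y$ such that
\[
X=\{(w,y)\in U\oplus Y:\ w|_Y=\Phi_0(y,\cdot)\}.
\]
Both $U\cong E[G]^r$ and $\Sel(Q)$ are symplectic, so
$Y\cong(U/\Sel(Q))^*$ is symplectic. We can thus choose an alternating
form $\Phi$ on $U^*$ such that $\Phi|_Y-\Phi_0$ is nondegenerate. The
graph $\mc N=\{(\Phi(y,\cdot),y):y\in U^*\}$ is a $G$-stable Lagrangian
in $H_{P_0}$, and $\mc N\cap U=\mc N\cap X=0$.

\emph{Step 2: the alternating form.} Let $P$ be disjoint from $Q\cup P_0$.
We have a decomposition into two Lagrangians
\[
H_{P_0\cup P}=(U\oplus U_P^*)\oplus(\mc N\oplus U_P).
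\]
The Lagrangian $\Sel^{P_0\cup P}$ meets the second summand trivially, by
(U2) and because $X\cap\mc N=0$. It is therefore the graph of an
alternating form $\Omega_P$ on $U\oplus U_P^*$. Its intersection with the
first summand is $\Sel(Q\cup P)$, so
\begin{equation}\label{e:radical}
\Sel(Q\cup P)\cong\text{the radical of }\Omega_P .
\end{equation}
If $P'\subset P$, then $\Omega_P$ restricts to $\Omega_{P'}$. Moreover,
identifying $U\oplus U_{P'}^*$ with $\Sel^{P_0\cup P'}$, we have
\begin{equation}\label{e:link}
\Omega_P(y,z)=\langle\loc_qy,z\rangle
\qquad(y\in\Sel^{P_0\cup P'},\ q\in P\smallsetminus P',\ z\in U_q^*).
\end{equation}

For every split $q$, (U1) identifies $U_q$ with the fixed space
$W/(t_1-1)W$. So for every $r$-tuple $P$ we may identify $U_P^*$ with a
fixed free $E[G]$-module $F$ of rank $r$. Put $\Omega_0=\Omega_\emptyset$.
Given a pairing $u$ on $U\times F$, a pairing $B$ on $F\times F$ and
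alternating forms $C,C'$ on $F$, consider the alternating form
\[
\Omega(C,B,C')=
\begin{pmatrix}\Omega_0&u&u\\-u^t&C&B\\-u^t&-B^t&C'\end{pmatrix}
\quad\text{on }U\oplus F\oplus F .
\]

\emph{Step 3: if $u$ is perfect, then for each $C$ the form
$\Omega(C,B,C)$ is nondegenerate for a Zariski dense open set of $B$.} It
is enough to find one such $B$. Take $B=C+2J$ with $J$ alternating. In
the coordinates $x+y$ and $x-y$ on $F\oplus F$, the form is the
orthogonal sum of
\[
\begin{pmatrix}\Omega_0&u\\-u^t&C+J\end{pmatrix}\qquad\text{and}\qquad -J .
\]
The first is nondegenerate for $J=-C$. The second is nondegenerate for
some $J$, because $F$ is symplectic. Both conditions are Zariski open on
the vector space of alternating forms, so they hold together for some
$J$.

\emph{Step 4: choice of the primes.} Let $Y'\subset H^1(Q',W)$ be a
submodule, for some set $Q'$ of ultraprimes. Call a pairing on
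$Y'\times F$ \emph{attainable} if it is given by
$y\mapsto(y(h_1),\dots,y(h_r))$ with
$h_1,\dots,h_r\in\Delta_{(t_1,1)}$. By Lemma \ref{l:cheb}, the attainable
pairings form a nonempty $p$-adically open set, and each of them is
realised by localisation at an $r$-tuple of new split ultraprimes. An
attainable pairing has an attainable extension to any larger module,
given by the same $h_i$. Its attainable extensions therefore form a
nonempty open, and hence Zariski dense, subset of the affine space of all
extensions.

Fix an attainable perfect pairing $u$ on $X\times F\cong U\times F$. We
construct disjoint $r$-tuples $P_1,P_2,\dots$ and pairings
$B_1,B_2,\dots$ on $F\times F$ by induction. Suppose that
$(u,B_1,\dots,B_{j-1})$ is attainable for the module
\[
\Sel^{P_0\cup\dots\cup P_{j-1}}\cong U\oplus F^{j-1}.
\]
Let $P_j$ realise this pairing, and let $C_j$ be the restriction of
$\Omega_{P_j}$ to $F$. By Step 3 we can choose $B_j$ so that
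$(u,B_1,\dots,B_j)$ is attainable and $\Omega(C_j,B_j,C_j)$ is
nondegenerate. This completes the inductive step. By \eqref{e:link},
\[
\Omega_{P_i\cup P_j}=\Omega(C_i,B_i,C_j)\qquad(i<j).
\]

Let $\mc Z_i$ be the Zariski closed set of alternating forms $C$ on $F$
for which $\Omega(C_i,B_i,C)$ is degenerate. By construction
$C_j\notin\mc Z_j$. If we had $C_j\in\mc Z_i$ for all $i<j$, the closed
sets $\mc Z_1\cap\dots\cap\mc Z_j$ would form an infinite strictly
decreasing chain, which is impossible. So $\Omega_{P_i\cup P_j}$ is
nondegenerate for some $i<j$, and by \eqref{e:radical} we may take
$P=P_i\cup P_j$.
\end{proof}

\subsection{Adjoint Selmer groups and level raising}\label{s:adjoint}

For $v\in S$ let $\mc L_v\subset H^1(v,\g_E)$ be the span of the image of
$Z_v$. For an ultraprime $q$ define $\mc L_q$ in the same way, using
$Z_q=\varprojlim_r\prod_{\mathfrak U}Z_{q_n}/\vpi^r$. The eigenvalues of
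$t_\ve$ on $\g_E$ are $a_\ve$, $1$ and $a_\ve^{-1}$. By (U1) and
\S\ref{s:steinberg}, the space $H^1(q,\g_E)$ is the direct sum of the
unramified line and the line $\mc L_q$. Let $H^1_{\mc L}(Q,\g_E)$ and
$H^1_{\mc L^\perp}(Q,\g_E(1))$ be the Selmer groups defined by the
$\mc L_v$ and by their annihilators.

\begin{lem}\label{l:adjoint}
Any finite set $Q$ can be enlarged by silent ultraprimes so that
$H^1_{\mc L^\perp}(Q,\g_E(1))=0$.
\end{lem}

\begin{proof}
Let $d_v$ be the dimension of the family at $v$. For $Q=\emptyset$, the
Greenberg--Wiles formula shows that the dimensions of the two Selmer
groups differ by
\[
\sum_{v\in S}(d_v-3)-\dim H^0(\R,\g_E)=1-1=0 .
\]
By (U2) and (U3), this difference does not change when the unramified
line at an ultraprime is replaced by another line. So the two groups have
the same dimension for every $Q$.

Suppose that they are nonzero, and take nonzero classes $\phi$ and
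$\phi'$ in them. The representations $\g_E$ and $\g_E(1)$ are
irreducible, so by Lemma \ref{l:cheb}(2) they are spanned by
$\phi(\Delta)$ and $\phi'(\Delta)$. Let $\gamma=(t_{-1},1)$. Both
representations have nonzero $\gamma$-coinvariants. Hence each of the
conditions $\phi(h)=0$ and $\phi'(h)=0$ defines in $\Delta_\gamma$ either
the empty set or a coset of a subgroup of infinite index in $\Delta$. Two
such sets cannot cover $\Delta_\gamma$. By Lemma \ref{l:cheb}(1) there is
a silent $q$ with $\loc_q\phi\neq0$ and $\loc_q\phi'\neq0$.

By (U3), any class in $H^1_{\mc L^\perp}(Q\cup\{q\},\g_E(1))$ is
orthogonal at $q$ to $\loc_q\phi$. It is also orthogonal to $\mc L_q$, so
it vanishes at $q$. The new dual Selmer group is thus contained in the
old one, and it does not contain $\phi'$. We conclude by induction.
\end{proof}

The next result is the relative deformation argument of
\cite[\S 6]{fkp-duke} in our setting.

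\begin{prop}\label{p:lift}
Suppose that $H^1_{\mc L^\perp}(Q,\g_E(1))=0$, and let $j$ be
sufficiently large. For almost all $n$ there is a continuous
representation $\rho':\Gamma_{S\cup Q_n}\to\GL_2(\co)$ with determinant
$\kappa$ such that:
\begin{enumerate}
\item $\rho'\equiv\rho\pmod{\vpi^j}$.
\item For every $v\in S\cup Q_n$ we have $\rho'|_{\Gamma_v}=\rho_v[\xi_v]$
with $\xi_v\in\vpi^jZ_v$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $D=\g_E(1)/\g(1)$. Apply Lemma \ref{l:bounded} with $\mc M_v$ the
annihilator of $Z_v$, and increase the resulting $c$ so that $\vpi^c$
also kills $D^\Gamma$. Let $b$ bound the depths of all our families for
almost all $n$, and let $j\geq 2b+2c+1$. Write $\Sigma=S\cup Q_n$. For
almost all $n$ the following hold:
\begin{enumerate}
\item[(a)] $\rho_v\equiv\rho|_{\Gamma_v}\pmod{\vpi^{j+c}}$ for all
$v\in\Sigma$.
\item[(b)] $\vpi^c$ kills every class in
$H^1(\Gamma_\Sigma,D[\vpi^{2c+1}])$ which is orthogonal to $Z_v$ for all
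$v\in\Sigma$.
\end{enumerate}
Fix such an $n$. For each $m\geq j+c$ we construct a representation
$\rho^{(m)}$ of $\Gamma_\Sigma$ modulo $\vpi^m$, with determinant
$\kappa$ and congruent to $\rho$ modulo $\vpi^j$. We also construct
$\xi_v\in\vpi^jZ_v$ such that $\rho_v[\xi_v]$ reduces to
$\rho^{(m)}|_{\Gamma_v}$. By (a), we can start at $m=j+c$ with $\rho$ and
$\xi_v=0$.

Given $\rho^{(m)}$, put $i=m-c\geq j$. For $s\leq2c+1$, consider the
problem of lifting $\rho^{(m)} \bmod \vpi^i$ to a representation modulo
$\vpi^{i+s}$ with determinant $\kappa$ which, at each $v\in\Sigma$, is
conjugate to $\rho_v[\xi_v]$ under $1+\vpi^i\g$. A set-theoretic lift
gives a global $2$-cocycle, and the local lifts give local
trivialisations of it. Together they define an obstruction class in
$H^2_c(\Gamma_\Sigma,\g/\vpi^s)$, which vanishes exactly when the problem
is solvable. By Poitou--Tate duality \cite[Chapter 5]{nekovar}, we regard
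this class as a linear form $o_s$ on $H^1(\Gamma_\Sigma,D[\vpi^s])$.
These forms are compatible with the inclusions among the $D[\vpi^s]$. The
existence of $\rho^{(m)}$ shows that $o_c=0$.

Let $\phi$ be a cocycle with values in $D[\vpi^{c+1}]$ which is
orthogonal to every $Z_v$. By (b), $\vpi^c\phi=\partial w$ for some
$w\in D[\vpi^{2c+1}]$. Then $\vpi w$ is invariant, so $\vpi^{c+1}w=0$,
and $w=\vpi^cw'$ with $w'\in D[\vpi^{2c+1}]$. The cocycle
$\phi-\partial w'$ takes values in $D[\vpi^c]$, whence
\[
o_{c+1}(\phi)=o_{2c+1}(\phi-\partial w')=o_c(\phi-\partial w')=0 .
\]
It follows that $o_{c+1}$ is a sum of local pairings with elements
$\eta_v\in Z_v$. By \eqref{e:taylor}, replacing each $\xi_v$ by
$\xi_v\pm\vpi^i\eta_v$, with the appropriate sign, makes $o_{c+1}$
vanish. We obtain $\rho^{(m+1)}$, since $i+c+1=m+1$. The local
conjugations can be absorbed by a further change of $\xi_v$ in
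$\vpi^iZ_v$, because $Z_v$ contains the coboundaries.

At this step the representation and the $\xi_v$ are unchanged modulo
$\vpi^{m-c}$. They therefore converge as $m\to\infty$, and the limit is
the required $\rho'$.
\end{proof}

\subsection{The general theorem}\label{s:general}

\begin{thm}\label{t:general}
Suppose that Assumptions A and B hold, and let $x>0$. There is a newform
$f$ of squarefree level $N_0N_1$, where $N_1>1$ and all prime factors of
$N_1$ exceed $x$, and there is a prime $\p\mid p$ of its coefficient
field, such that $H^1_f(L,V_\p(A_f))=0$.
\end{thm}

\begin{proof}
Apply Lemma \ref{l:flip}, Proposition \ref{p:kill} and Lemma
\ref{l:adjoint} in this order. Silent ultraprimes do not affect
$\Sel(Q)$, so we obtain a nonempty set $Q$ with
\[
\Sel(Q)=0,\qquad H^1_{\mc L^\perp}(Q,\g_E(1))=0 .
\]
Put $\Lambda=T\otimes\co[G]$, and let $\Lambda_v^-$ be its image in
$W_v^-$. Apply Lemma \ref{l:bounded} to $\Lambda$. For $v\in Q\cup\{p\}$
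take $\mc M_v$ to be the kernel of the map to
$H^1(v,W_v^-/\Lambda_v^-)$, and impose no condition at the other primes.
Let $c_1$ be the resulting constant, let $c_2$ be the $\vpi$-adic
valuation of $\alpha^{|G|}-1$, and put $r=c_1+c_2+1$. For almost all $n$,
$\vpi^{c_1}$ kills
\begin{equation}\label{e:finite}
\ker\Bigl(H^1(\Gamma_{S\cup Q_n},\Lambda/\vpi^r)\to
\bigoplus_{v\in Q_n\cup\{p\}}H^1(\Gamma_v,\Lambda_v^-/\vpi^r)\Bigr).
\end{equation}

Take $j$ large. Then take such an $n$ for which Proposition \ref{p:lift}
gives a representation $\rho'$ and all primes in $Q_n$ exceed $x$. Since
$j$ is large, $\rho'$ is absolutely irreducible. At each
$v\in Q_n\cup\{p\}$ it has an unramified rank one quotient, given by a
character $\psi_v'$, and this quotient agrees modulo $\vpi^r$ with the
quotient of $T$ used in \eqref{e:finite}. The value of $\psi'_v$ on
Frobenius is $\pm1$ for $v\in Q_n$. For $v=p$ it is congruent to $\alpha$
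modulo $\vpi^r$, and is so close to $\alpha$ that it differs from $\pm1$.

Thus $\rho'$ is finitely ramified, odd, ordinary of weight two and
$p$-distinguished, and it is crystalline at $p$. If
$\bar\rho^{\mathrm{ss}}=1\oplus\bar\kappa$, then an irreducible
representation with these properties is modular by the main theorem of
Skinner and Wiles \cite{sw}. If $\bar\rho(\Gamma)=\GL_2(\F_p)$, it is
modular by \cite{wiles} and \cite{tw}, since $\bar\rho$ is modular and
semistable. So $\rho'$ comes from a newform $f$ and a prime $\p$.

At $v\in S\smallsetminus\{p\}$ the conductors of $\rho$ and $\rho'$
agree. At $v\in Q_n$ inertia acts unipotently. It acts nontrivially,
because the Frobenius eigenvalues $\pm v,\pm1$ are impossible at a prime
of good reduction. By local--global compatibility, the level of $f$ is
$N_0\prod_{v\in Q_n}v$.

Define $W'$, $\Lambda'$ and $\Lambda_v'^{-}$ from $\rho'$ as before, and
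suppose that $H^1_f(\Q,W')\neq0$. Choose
$y\in H^1(\Gamma_{S\cup Q_n},\Lambda')$ which maps into this space and is
not divisible by $\vpi$ modulo torsion. Its image in
$H^1(\Gamma_{S\cup Q_n},\Lambda/\vpi^r)$ has annihilator exactly
$(\vpi^r)$.

For $v\in Q_n\cup\{p\}$, the image of $y$ in
\[
H^1(\Gamma_v,\Lambda_v'^{-})=\bigoplus_{w\mid v}H^1(L_w,\co(\psi_v'))
\]
is torsion. For $v=p$ this is the Selmer condition, and for $v\in Q_n$ it
holds because $H^1(\Gamma_v,W')=0$. The torsion submodule of
$H^1(L_w,\co(\psi'_v))$ is zero if $\psi'_v(\mathrm{Frob}_w)=1$, and is
killed by $\psi'_v(\mathrm{Frob}_w)-1$ otherwise. So it is zero for
$v\in Q_n$ and is killed by $\vpi^{c_2}$ for $v=p$. Hence $\vpi^{c_2}y$
reduces to an element of \eqref{e:finite}. This gives $r\leq c_1+c_2$, a
contradiction.
\end{proof}

\subsection{Rank zero quotients over arbitrary number fields}
\label{s:eisenstein}

It remains to find an initial form satisfying Assumption B.

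\begin{lem}\label{l:parity}
Suppose that $\bar\rho^{\mathrm{ss}}=1\oplus\bar\kappa$, that
$p\nmid|G|$, and that all primes dividing $pN_0$ split completely in $L$.
Let $g\in G$ be a complex conjugation. For every orthogonal irreducible
$\tau$,
\[
s_\tau\equiv s_1\dim\tau+\dim\tau^{g=-1}\pmod2 .
\]
In particular, Assumption B holds with $\ve=(-1)^{s_1+1}$.
\end{lem}

\begin{proof}
The $s_\tau$ do not change when we extend scalars, so in this proof we
enlarge $E$. We may assume that all irreducible representations of $G$
are defined over $E$. We may also assume that $T/\vpi=k\oplus k(1)$,
where $k$ is the residue field. To arrange this, make $\bar\rho$ upper
triangular, adjoin a square root of the uniformiser, and conjugate by the
diagonal matrix whose entries are that square root and $1$.

Since $p\nmid|G|$, the representation $\tau$ has a stable lattice
$M_\tau$ with a perfect invariant symmetric form. So
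$T_\tau=T\otimes M_\tau$ has a perfect alternating pairing to $\co(1)$,
and
\[
\overline T:=T_\tau/\vpi=\bar\tau\oplus\bar\tau(1).
\]
Let $\mc F_v\subset H^1(\Gamma_v,\overline T)$ be the image of
$H^1_f(\Q_v,T_\tau)$. It is also the preimage of
$H^1_f(\Q_v,T_\tau\otimes E/\co)$, and it is Lagrangian by
\cite[Proposition 3.8]{bk}. By Flach's theorem \cite{flach}, the quotient
of $H^1_f(\Q,T_\tau\otimes E/\co)$ by its divisible part has a perfect
skew-symmetric pairing. This pairing is compatible with the action of
$\co$, and is alternating because $p$ is odd. So the quotient has an even
number of cyclic factors. The Selmer group $H^1_{\mc F}(\Q,\overline T)$
maps onto the $\vpi$-torsion of $H^1_f(\Q,T_\tau\otimes E/\co)$, with
kernel of dimension $\dim H^0(\Q,\overline T)$. Thus
\begin{equation}\label{e:par1}
s_\tau\equiv\dim H^1_{\mc F}(\Q,\overline T)+\dim H^0(\Q,\overline T)
\pmod 2 .
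\end{equation}

If $v\nmid pN_0$, inertia acts on $T_\tau$ through a group of order prime
to $p$. So $T_\tau$ is the sum of an unramified $\Gamma_v$-module and a
module with no cohomology, and $\mc F_v$ is the unramified subspace. Put
$\mc F'_v=\mc F_v$ for these $v$. For $v\mid pN_0$ let $\mc F'_v$ be the
Lagrangian $H^1(\Gamma_v,\bar\tau(1))$. At the primes dividing $pN_0$ the
representation $\tau$ is locally trivial. So there the pair
$(\mc F_v,\mc F'_v)$ is the sum of $\dim\tau$ copies of the corresponding
pair for the trivial representation. By global duality and
\eqref{e:three},
\begin{equation}\label{e:par2}
\dim H^1_{\mc F}(\Q,\overline T)\equiv
\dim H^1_{\mc F'}(\Q,\overline T)+b_1\dim\tau\pmod2,
\end{equation}
with $b_1$ independent of $\tau$.

Finally, $H^1_{\mc F'}(\Q,\overline T)$ is the direct sum of a Selmer
group for $\bar\tau(1)$ and its dual Selmer group for $\bar\tau$. The
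first has no condition at $v\mid pN_0$ and the unramified condition
elsewhere. By the Greenberg--Wiles formula, the difference of their
dimensions is
\[
\dim H^0(\Q,\bar\tau(1))-\dim H^0(\Q,\bar\tau)+b_2\dim\tau-\dim\tau^{g=-1},
\]
where $b_2$ comes from the primes dividing $pN_0$ and is independent of
$\tau$. The sum of the two dimensions has the same parity as their
difference. Combining this with \eqref{e:par1} and \eqref{e:par2} gives
\[
s_\tau\equiv(b_1+b_2)\dim\tau+\dim\tau^{g=-1}\pmod 2 .
\]
Taking $\tau$ trivial shows that $b_1+b_2\equiv s_1\pmod 2$.
\end{proof}

We can now prove Theorem \ref{t:main}, in the following form.

\begin{cor}\label{c:main}
Let $K$ be a number field and $m\geq1$. There is a newform $f$ of
squarefree level prime to $m$, and a prime $\p$ of its coefficient field,
such that $A_f(K)$ and the $\p$-primary part of the Tate--Shafarevich
group of $A_f/K$ are finite.
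\end{cor}

\begin{proof}
Let $L$ be the Galois closure of $K$. Choose a prime $p\geq5$ which
splits completely in $L$ and does not divide $|G|$. Choose a prime
$N_0\nmid m$ which splits completely in $L(\mu_p)$. Then $p$ divides the
numerator of $(N_0-1)/12$. By \cite[Proposition II.9.7]{mazur} there are
a newform $f_0$ of level $N_0$ and a prime $\p_0\mid p$ such that
$a_v(f_0)\equiv1+v\pmod{\p_0}$ for all primes $v\neq N_0$. In particular
$f_0$ is ordinary at $\p_0$ and
$\bar\rho^{\mathrm{ss}}=1\oplus\bar\kappa$. So Assumption A holds, and
Assumption B holds by Lemma \ref{l:parity}.

Theorem \ref{t:general}, with $x=m$, gives $f$ and $\p$ with
$H^1_f(L,V_\p(A_f))=0$. Hence $H^1_f(K,V_\p(A_f))=0$, which says that the
$\p^\infty$-Selmer group of $A_f/K$ is finite. This gives the assertion
about the Tate--Shafarevich group. It also shows that $A_f(K)\otimes\Q$,
a vector space over the coefficient field, becomes zero after completion
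at $\p$. So $A_f(K)$ is finite.
\end{proof}

\begin{rem}
If $N$ is any multiple of the level of $f$, there is a nonconstant map
$X_0(N)\to A_f$ over $\Q$. So $X_0(N)(K)$ lies in the preimage of the
torsion subgroup of $A_f(K)$, and it can be computed once $f$ is known.
Our proof gives no bound for the level of $f$.
\end{rem}

\subsection{Non-vanishing of Dirichlet twists}\label{s:twists}

To pass from Selmer groups to $L$-values we use the following case of a
theorem of Wan \cite{wan}, which extends work of Skinner and Urban. Let
$F$ be a totally real field and let $p\geq11$ split completely in $F$.
Let $h$ be a Hilbert newform over $F$ of parallel weight two, trivial
character and level prime to $p$, which is special at some finite place.
Suppose that its $p$-adic representation $V_h$ is ordinary and
distinguished at all primes above $p$, with residual image
$\GL_2(\F_p)$. If $H^1_f(F,V_h)=0$, then $L(h,1)\neq0$.

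\begin{cor}\label{c:twists}
For every $m\geq1$ there are infinitely many newforms $f$, of squarefree
level prime to $m$, such that $L(f/\Q(\mu_m),1)\neq0$.
\end{cor}

\begin{proof}
The $L$-function in question is the product of the entire functions
$L(f,\chi,s)$, over the primitive $\chi$ of conductor dividing $m$. We
may therefore assume that $4\mid m$. Put $L=\Q(\mu_m)=F(i)$, where $F$ is
the maximal real subfield.

The curve $y^2+xy=x^3+b$ has $c_4=1$ and discriminant $-b(1+432b)$, so it
is semistable for every integer $b\neq0$. Choose $b$ so that the
discriminant is prime to $m$. Let $f_0$ be the associated newform
\cite{wiles}, \cite{tw}, with level $N_0$ and root number $w$. The curve
has no complex multiplication. By \cite{serre72} and \cite{serre81} there
is a good ordinary prime $p\geq11$ with $p\equiv1\pmod m$ and
$\bar\rho(\Gamma)=\GL_2(\F_p)$. Then Assumption A holds.

The orthogonal irreducible representations of $G=(\Z/m)^\times$ are the
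characters $\chi$ with $\chi^2=1$. The $p$-parity theorem for elliptic
curves over $\Q$ \cite[Theorem 1.4]{dd-squares}, applied to the twist by
$\chi$, gives $(-1)^{s_\chi}=w\,\chi(-N_0)$. So Assumption B holds with
$g=-N_0$ and $\ve=-w$.

Theorem \ref{t:general} now gives infinitely many $f$ of squarefree level
prime to $m$ with $H^1_f(L,V_\p(A_f))=0$. By construction they are
ordinary at $\p$, have level prime to $p$, and have residual
representation $\bar\rho$. Let $\chi_4$ be the character of $\Q(i)$, and
let $h_1$ and $h_2$ be the base changes to the abelian field $F$ of $f$
and $f\otimes\chi_4$. The Selmer group over $L$ is the direct sum of the
Selmer groups of $h_1$ and $h_2$ over $F$, so both of these vanish. Both
forms are special above $N_0$ and satisfy the other hypotheses of Wan's
theorem. Therefore $L(f/L,1)=L(h_1,1)L(h_2,1)\neq0$.
\end{proof}

\end{document}
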